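# The volume density of harmonic manifolds and the Lichnerowicz conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all volume densities of harmonic manifolds. A harmonic manifold is flat, or locally a compact rank one symmetric space, or has the density of a Damek–Ricci space. We deduce the Lichnerowicz conjecture for all complete harmonic manifolds of finite volume, and in particular for all compact ones. We also show that the original local conjecture holds exactly in those dimensions where there is no nonsymmetric Damek–Ricci space. This includes dimension six.

## 1. Introduction

Let $M$ be a connected Riemannian manifold of dimension $n=m+1\ge 2$. For a unit vector $v$, let $A_v$ be the normal Jacobi tensor along the geodesic $\gamma_v$ with $A_v(0)=0$ and $A_v'(0)=I$. The manifold is *harmonic* if the germ $f(t)=\det A_v(t)$ does not depend on $v$. We call $f$ the *density*. Completeness is not part of the definition.

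The Lichnerowicz conjecture asserts that a harmonic manifold is flat or locally symmetric of rank one. Damek and Ricci [DR] found counterexamples, the smallest of dimension 7.

A *Damek–Ricci space* is a simply connected Lie group with a left-invariant metric whose Lie algebra is an orthogonal sum $\mathfrak v\oplus\mathfrak z\oplus\mathbb R\xi$. Here $\mathfrak v\oplus\mathfrak z$ is of Heisenberg type, $|\xi|=1$, and $\operatorname{ad}\xi$ equals $\frac12$ on $\mathfrak v$ and $1$ on $\mathfrak z\neq0$. We allow $\mathfrak v=0$, which gives real hyperbolic space. With $k=\dim\mathfrak z$, the density is
$$f_{m,k}(t)=\bigl(2\sinh\tfrac t2\bigr)^m\bigl(\cosh\tfrac t2\bigr)^k .$$

### Previous results

* The conjecture holds for $n\le4$ (Lichnerowicz [Li], Walker [Wa]) and for $n=5$ (Nikolayevsky [Ni]).
* It holds for compact simply connected manifolds (Szabó [Sz]).
* It holds for compact manifolds of negative curvature (Besson–Courtois–Gallot [BCG], using [BFL, FL]). Knieper [Kn] extended this to compact manifolds that have no focal points or have Gromov hyperbolic fundamental group.
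* On a nonflat finite volume harmonic manifold without conjugate points, the geodesic flow is topologically transitive (Zimmer [Zi]).
* A noncompact simply connected *homogeneous* harmonic manifold is flat or, up to scale, a Damek–Ricci space (Heber [He]).
* The density is an exponential polynomial [Ni]. In the complete, simply connected, noncompact case, subexponential growth implies flatness [RS, Ni]. In the same setting, Knieper [Kn] proved that purely exponential growth, rank one, Gromov hyperbolicity and the Anosov property are equivalent. He left open Peyerimhoff's question whether every nonflat example has purely exponential growth.
* The densities of $\mathbb CH^N$ and $\mathbb HH^N$ characterize these spaces among Kähler, respectively quaternionic Kähler, harmonic manifolds (Ramachandran–Ranjan [RR]).

### New results

**Theorem A.** *A harmonic manifold $M$, not necessarily complete, satisfies one of the following.*

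1. *$M$ is flat.*
2. *$M$ is locally isometric to a compact rank one symmetric space.*
3. *$M$ is locally isometric to a complete, simply connected, noncompact harmonic manifold $X$. After rescaling, its density is that of a Damek–Ricci space of the same dimension.*

In case 3 we have $f(t)\sim2^{-k}e^{(m+k)t/2}$. Knieper's equivalences therefore give the following corollary. In particular, the higher rank harmonic manifolds contemplated in [Zi] do not exist.

**Corollary B.** *Every complete, simply connected, noncompact, nonflat harmonic manifold has purely exponential volume growth and rank one, is Gromov hyperbolic, and has Anosov geodesic flow.*

**Theorem C.** *Every complete harmonic manifold of finite volume is flat or locally symmetric of rank one. The same holds for every complete harmonic manifold whose recurrent unit vectors have positive Liouville measure.*

**Theorem D.** *(a) A harmonic manifold with the density of $\mathbb CH^N$ or of $\mathbb HH^2$ is locally isometric to that space.*

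*(b) The Lichnerowicz conjecture holds in dimension $n$ if and only if there is no nonsymmetric Damek–Ricci space of dimension $n$. In particular it holds for $n=6,8,9,10$, and for all $n=2^j+1$ and $n=2^j+2$.*

We do not prove that every $X$ in Theorem A is homogeneous. Proposition 6 shows that $X$ becomes homogeneous at infinity in almost every direction.

### Method

The identity $\det A_v=f$ has a uniqueness property over the reals, which makes the metric in polar coordinates algebraic over $f$ and its derivatives. The metric can therefore be continued to complex radii. The first complex zeros of $f$ correspond to focal submanifolds, and reflection in these submanifolds forces $f$ to be periodic. The proofs do not use [BCG, BFL, FL].

Several ideas have known antecedents. The determinant identity (4) is essentially Nikolayevsky's. The positivity in Section 4 is modelled on the adapted complex structures of Lempert and Szőke [LS], and the single-valuedness argument there on Calabi's diastasis [Ca]. Section 5 is a complex analogue of the focal geometry of Blaschke manifolds [Be, Sz].

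## 2. Preliminaries

We use the following classical facts; see [Be] and [AS, §2].

Harmonic manifolds are Einstein, hence real analytic. Let $R_v$ be the Jacobi operator and $R_v'$ its derivative along $\gamma_v$. Then $\operatorname{tr}R_v$ and $\operatorname{tr}R_v^2$ are constants determined by $f$. Hence the curvature is bounded. Also, a harmonic manifold with the density of a space form has constant curvature, by the equality case of Cauchy–Schwarz.

If $R'_v=0$ for all $v$, then $M$ is locally symmetric. A locally symmetric harmonic manifold is flat or of rank one. Finally, $f(t)=t^m+\cdots$ and $f(-t)=(-1)^mf(t)$.

Fix $o\in M$, and let $S_o$ be the unit sphere of $T_oM$. Choose $r_0\in(0,\infty]$ such that $\exp_o$ is a diffeomorphism on the ball of radius $r_0$. Let $B_v$ be the Jacobi tensor with $B_v(0)=I$ and $B_v'(0)=0$. Using parallel transport, put
$$Q_v(t)=-A_v(t)^{-1}B_v(t)\in\operatorname{End}(v^\perp),\qquad 0<t<r_0 .$$
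We often drop the subscript. Constancy of Wronskians shows that $Q$ is symmetric and that $Q'=(A^TA)^{-1}$. Thus
$$Q'>0,\qquad \det Q'=f^{-2},\qquad g=dt^2+Q_v'(t)^{-1}\tag{1}$$
in polar coordinates on $S_o\times(0,r_0)$. The Jacobi equation gives
$$Q_v(t)=-t^{-1}I+\tfrac t3R_v+\tfrac{t^2}{12}R_v'+O(t^3).\tag{2}$$

The Jacobi tensor that vanishes at time $s$ and has derivative $I$ there is
$$A(t,s)=A(t)\bigl(Q(t)-Q(s)\bigr)A(s)^T.\tag{3}$$
Its determinant is $f(t-s)$. Hence
$$\det\bigl(Q(t)-Q(s)\bigr)=\frac{f(t-s)}{f(t)f(s)},\tag{4}$$
or equivalently
$$f(t)\det\bigl(B(s)+A(s)Q(t)\bigr)=f(t-s).\tag{5}$$
Differentiating (5) at $s=0$ gives
$$\operatorname{tr}Q=-f'/f.\tag{6}$$

The left side of (5) is a finite sum of products of a function of $s$ and a function of $t$. So the derivatives of $f$ span a space of finite dimension $d$. This is Nikolayevsky's theorem that $f$ is an exponential polynomial. In particular, $f$ is entire of order at most one. Put
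$$F=(f,f',\dots,f^{(d-1)}).$$

We will repeatedly use an elementary fact, which follows by writing the matrices in block form.

**(V)** Let $Y(t)$ be an analytic family of complex symmetric matrices. The order of vanishing of $\det Y$ at $t_0$ is at least $\dim\ker Y(t_0)$. Equality holds if the bilinear form $Y'(t_0)$ is nondegenerate on $\ker Y(t_0)$.

## 3. Algebraicity

We regard $Q_v(t)$ as a symmetric endomorphism of $T_oM$ that kills $v$. Determinants are still taken on $v^\perp$. For the basic properties of semialgebraic sets we refer to [BCR, Ch. 2].

**Lemma 1.** *There is a semialgebraic map $\Xi$ such that $Q_v(t)=\Xi(v,F(t))$ for all $v\in S_o$ and $0<t<r_0$.*

*Proof.* Fix $v$ and $t$. We claim that $Q_v(t)$ is the only *real* symmetric $Y$ with $Yv=0$ that satisfies
$$f(t)\det\bigl(B_v(s)+A_v(s)Y\bigr)=f(t-s)\tag{7}$$
as power series in $s$.

If (7) holds, then by analyticity it holds for $0<s<r_0$. So $\det(Y-Q_v(s))$ vanishes to order $m$ at $s=t$. The kernel of $Y-Q_v(t)$ in $v^\perp$ is real, and $Q_v'(t)$ is positive definite. By (V) this kernel has dimension $m$, which proves the claim.

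The Taylor coefficients of $A_v$ and $B_v$ at $0$ are polynomials in $v$. Each $f^{(j)}(t)$ is a fixed linear form in $F(t)$. Hence the coefficients of (7) are polynomial equations in $(v,F,Y)$, and they define a real algebraic set. The pairs $(v,F)$ over which this set has exactly one point form a semialgebraic set. Let $\Xi(v,F)$ be that point. ∎

**Lemma 2.** *(a) For each $v\in S_o$ there is a closed discrete set $E\subset\mathbb C$, containing the zeros of $f$, such that $Q_v$ continues analytically along every path in $\mathbb C\setminus E$ that starts in $(0,r_0)$.*

*(b) For some $v_0\in S_o$, the set $E$ can be chosen so that the germ of $(v,t)\mapsto Q_v(t)$ continues holomorphically in all variables along $\{v_0\}\times\alpha$, for every such path $\alpha$.*

*Proof.* We prove (b). Take an analytic chart of $S_o$ that extends to a chart of the complexified sphere on a polydisc $\Omega$. Write $\Omega_{\mathbb R}$ for its real points. Let $q(v,t)$ be a matrix entry of $Q$.

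The domain of $\Xi$ has a finite semialgebraic partition with the following property. On each piece, the corresponding entry of $\Xi$ satisfies a polynomial equation $P(v,F,q)=0$, and $P(v,F,\cdot)$ is a nonzero polynomial at every point of the piece.

One piece contains $(v,F(t))$ for a set of $(v,t)\in\Omega_{\mathbb R}\times(0,r_0)$ of positive measure. By analyticity, its equation holds on all of $\Omega_{\mathbb R}\times(0,r_0)$. So $q$ is algebraic over the fraction field of the ring $\mathcal O(\Omega\times\mathbb C)$ of holomorphic functions.

Take the minimal polynomial of each entry and clear denominators. Let $\delta\in\mathcal O(\Omega\times\mathbb C)$ be the product of $f$, the leading coefficients and the discriminants. Then $\delta\not\equiv0$, and by the implicit function theorem the roots continue along all paths in $\{\delta\ne0\}$. Choose a real $v_0$ with $\delta(v_0,\cdot)\not\equiv0$, and let $E$ be the zero set of $\delta(v_0,\cdot)$.

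Part (a) follows from the same argument with $v$ fixed and with the ring $\mathcal O(\mathbb C)$. ∎

## 4. Positivity in a strip

Let $\tau$ be the least positive number with $f(i\tau)=0$. Put $\tau=\infty$ if there is none. Define
$$\Sigma=\{|\operatorname{Im}t|<\tau/2\},\qquad \Sigma^+=\{0<\operatorname{Im}t<\tau/2\}.$$

**Proposition 3.** *For every unit vector $v$, the function $Q_v$ extends holomorphically to $\Sigma$ minus the real zeros of $f$. It satisfies $Q_v(\bar t)=\overline{Q_v(t)}$. Moreover $\operatorname{Im}Q_v>0$ on $\Sigma^+$, and $Q_v'>0$ at real points.*

*The function $f$ has no zeros with $0<|\operatorname{Im}t|<\tau$.*

*Proof.* Take $E$ from Lemma 2(a), with $o$ the foot point of $v$. Pick $r\in(0,r_0)\setminus E$. Since $Q'(r)>0$, we have $\operatorname{Im}Q>0$ just above $r$. Continue $Q$ from there along paths in $\Sigma^+\setminus E$. Continuing (4) separately in its two variables shows that any two branches $Q_1,Q_2$ satisfy
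$$\det\bigl(Q_1(t)-\overline{Q_2(s)}\bigr)=\frac{f(t-\bar s)}{f(t)\overline{f(s)}}.\tag{8}$$

For $s=t$ the right side is nonzero, by the definition of $\tau$. Taking $Q_1=Q_2$ shows that $\operatorname{Im}Q$ is never singular. It therefore stays positive definite on every branch.

Now write $Q_j(t)=X_j+iY_j$ for two branches at the same point. By (8),
$$\bigl|\det\bigl(X_1-X_2+i(Y_1+Y_2)\bigr)\bigr|=\det 2Y_1=\det 2Y_2 .$$
On the other hand, simultaneous diagonalization gives
$$\bigl|\det\bigl(X_1-X_2+i(Y_1+Y_2)\bigr)\bigr|\ge\det(Y_1+Y_2)\ge\sqrt{\det2Y_1\det2Y_2},$$
with equality throughout only if $X_1=X_2$ and $Y_1=Y_2$. So $Q$ is single valued on $\Sigma^+\setminus E$.

For real $y\neq0$, the function $y^TQy$ takes values in the upper half-plane. Its isolated singularities are therefore removable, and its imaginary part remains positive at them. Thus $Q$ is holomorphic on $\Sigma^+$, with $\operatorname{Im}Q>0$. By (6),
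$$\|\operatorname{Im}Q_v\|\le|\operatorname{Im}(f'/f)|.\tag{9}$$
So $\operatorname{Im}Q$ tends to $0$ at real points where $f\ne0$, and Schwarz reflection gives the extension. At such points $Q'\ge0$ and $\det Q'=f^{-2}$, so $Q'>0$.

Finally, the matrix on the left of (8) has positive definite imaginary part, so it is invertible. Every $\zeta$ with $0<\operatorname{Im}\zeta<\tau$ has the form $t-\bar s$ with $t,s\in\Sigma^+\setminus E$. Hence $f(\zeta)\ne0$. The lower half-plane follows by conjugation. ∎

## 5. Reflection in a complex focal submanifold

**Proposition 4.** *Let $\zeta\ne0$ be a zero of $f$ with $\operatorname{Im}\zeta=0$ or $\operatorname{Im}\zeta=\tau$. Then its order $\ell$ is at most $m$, and*
$$f(\zeta-s)=(-1)^\ell f(\zeta+s).$$

*Proof.* **Step 1: a complex Riemannian manifold.** Take $v_0$ and $E$ from Lemma 2(b). Choose a real $x$ such that $t_\pm=x\pm\zeta/2$ lie outside $E$. Choose a simple arc $\alpha\subset\mathbb C\setminus E$ from $t_-$ to $t_+$ whose interior lies in $\Sigma$ and contains a point $r\in(0,r_0)$.

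By Lemma 2(b), $Q$ continues from $(v_0,r)$ to a holomorphic function on $\widehat M=\Omega\times D$. Here $\Omega$ is a small complex neighbourhood of $v_0$, and $D\subset\mathbb C\setminus E$ is a simply connected neighbourhood of $\alpha$. Since $\det Q'=f^{-2}$, formula (1) defines a nondegenerate holomorphic metric $g$ on $\widehat M$. Near $(v_0,r)$ it is the complexification of the metric of $M$.

The curve $\gamma(t)=(v_0,t)$ is a geodesic with $g(\dot\gamma,\dot\gamma)=1$. Let $\mathcal U$ be a small connected neighbourhood of $\dot\gamma(r)$ in the complex manifold $\{w\in T\widehat M: g(w,w)=1\}$. For $w\in\mathcal U$, let $c_w$ be the geodesic with $\dot c_w(r)=w$. It is defined on a fixed simply connected neighbourhood of $\alpha$ and depends holomorphically on $w$.

The real vectors form a totally real submanifold of $\mathcal U$ of maximal dimension. So the identity theorem gives, along every $c_w$ and in a parallel orthonormal frame,
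$$\det A(t,s)=f(t-s).\tag{10}$$

**Step 2: the conjugate point is nondegenerate.** Let $w\in\mathcal U$ be real. Near time $r$, the geodesic $c_w$ is a geodesic $\gamma_v$ of $M$, where $v$ is close to $v_0$ but may have a different foot point. The Jacobi equation continues $A_v$ and $B_v$, and hence $Q=Q_v$, to a neighbourhood of $\alpha$. Along the interior of $\alpha$, this $Q$ agrees with the function of Proposition 3. Put
$$K=\ker\bigl(Q(t_+)-Q(t_-)\bigr).$$

We claim that $K$ is spanned by real vectors, and that on the real vectors of $K$ the form $Q'(t_+)$ is real and definite. If $\zeta$ is real, this is immediate from Proposition 3.

Suppose $\operatorname{Im}\zeta=\tau$. Then $\operatorname{Im}Q(t_+)\ge0\ge\operatorname{Im}Q(t_-)$. For $y\in K$, taking the imaginary part of $\bar y^T(Q(t_+)-Q(t_-))y=0$ shows that both $\operatorname{Im}Q(t_\pm)$ kill $y$. So $K$ is the common kernel of the real matrices $\operatorname{Im}Q(t_\pm)$ and $\operatorname{Re}(Q(t_+)-Q(t_-))$.

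For a real nonzero $y\in K$, put $\chi(t)=y^TQ(t)y$. This function is real at $t_+$ and has positive imaginary part on a half-disc below $t_+$. The leading term $a(t-t_+)^j$ of $\chi(t)-\chi(t_+)$ must therefore have $j=1$ and $a<0$. This proves the claim.

By (4) and (V), $\dim K=\ell$. In particular $\ell\le m$. By (3), $A(t_+,t_-)$ has corank $\ell$ for real $w$. Applying the identity theorem to its minors, the corank is at least $\ell$ for all $w\in\mathcal U$. By (10) and (V) it is at most $\ell$. Thus *the corank equals $\ell$ throughout $\mathcal U$.*

Along $\gamma$, take a real nonzero $y\in K$ and put
$$J(t)=A(t)\bigl(Q(t)-Q(t_-)\bigr)y.$$
This normal Jacobi field vanishes at $t_\pm$, and $J'(t_+)=A(t_+)Q'(t_+)y$. Hence
$$g\bigl(J'(t_+),J'(t_+)\bigr)=y^TQ'(t_+)y\ne0.\tag{11}$$

**Step 3: the focal submanifold.** Let $P$ be a small neighbourhood of $\dot\gamma(t_-)$ in the unit quadric of $T_{\gamma(t_-)}\widehat M$. For $b\in P$, let $\sigma_b$ be the geodesic with $\dot\sigma_b(t_-)=b$. By Step 2, the map $b\mapsto\sigma_b(t_+)$ has constant rank $m-\ell$. After shrinking $P$, its image is a complex submanifold $V$ of codimension $\ell+1$ through $q=\gamma(t_+)$.

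The unit normal bundle
$$\mathcal N=\{u\in T\widehat M|_V:\ u\perp TV,\ g(u,u)=1\}$$
is a complex manifold of dimension $m$. By the Gauss lemma, $\nu(b)=\dot\sigma_b(t_+)$ lies in $\mathcal N$. A Jacobi field is determined by its value and derivative at $t_+$, so $\nu$ is an immersion. Its image therefore contains a neighbourhood of $u_0=\dot\gamma(t_+)$ in $\mathcal N$.

The Wronskian of two Jacobi fields that vanish at $t_-$ is zero. Hence $J'(t_+)\perp T_qV$. By (11), we can normalize $J'(t_+)$ to a unit vector $u_1\perp u_0$. The circle
$$u_0\cos\theta+u_1\sin\theta$$
lies in $\mathcal N$ and joins $u_0$ to $-u_0$.

For $u\in\mathcal N$ near this circle and for small $s$, put $\mathcal E(u,s)=\exp(su)$. Let $j(u,s)$ be the Jacobian of $\mathcal E$, taken with respect to a Riemannian volume form near $q$ and a local holomorphic volume form on $\mathcal N$.

We have $\mathcal E(\nu(b),s)=\sigma_b(t_++s)$. So for $u$ near $u_0$, (10) shows that $j(u,\cdot)$ is a nonzero constant multiple of $f(\zeta+\cdot)$. Thus
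$$f(\zeta+s)\,\partial_sj(u,s)=f'(\zeta+s)\,j(u,s).$$
This identity is holomorphic in $u$ and does not depend on the volume form chosen on $\mathcal N$. It persists along the circle, so it holds at $-u_0$.

But $\mathcal E(-u,s)=\mathcal E(u,-s)$, so $j(-u_0,s)$ is a nonzero constant multiple of $f(\zeta-s)$. Therefore $f(\zeta-s)$ and $f(\zeta+s)$ are proportional. Their leading terms give the factor $(-1)^\ell$. ∎

## 6. The possible densities

**Proposition 5.** *Either $M$ satisfies case 1 or 2 of Theorem A, or, after rescaling, $f=f_{m,k}$ with $1\le k\le m$. In the latter case $M$ is locally isometric to a complete simply connected harmonic manifold $X$ without conjugate points.*

*Proof.* For each zero $\zeta$ as in Proposition 4, the parity of $f$ gives
$$f(t+2\zeta)=\pm f(t).\tag{12}$$
A nonconstant entire function is not doubly periodic. So if $\tau<\infty$, the only real zero of $f$ is $0$. If $\tau=\infty$, all zeros are real by Proposition 3.

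The function $f(t)/t^m$ is even, has order at most one, and equals $1$ at the origin. By Hadamard's factorization theorem, it is determined by its zeros and their orders. There are three cases.

*Case 1: the only zero is $0$.* Then $f=t^m$, and $M$ is flat.

*Case 2: $\tau=\infty$ and there is a positive zero.* Rescale so that the least positive zero is $\pi$. By parity and (12), the zero set is $\pi\mathbb Z$, and the zero at $2\pi$ has order $m$. By (4), (V) and the positivity of $Q'$, we get $Q(s+2\pi)=Q(s)$ for real $s\notin\pi\mathbb Z$, and hence everywhere.

By (9), $Q$ has at most simple poles at the points of $\pi\mathbb Z$, and $\operatorname{Im}Q$ is bounded on $|\operatorname{Im}t|\ge1$. So for a suitable real constant matrix $P_v$, the function
$$Q_v(t)+\tfrac12\cot\tfrac t2\,I-\tan\tfrac t2\,P_v$$
is entire and periodic with bounded imaginary part. It is therefore constant. The coefficient of $t^2$ in (2) then vanishes, so $R_v'=0$ for all $v$. Thus $M$ is locally symmetric of rank one. It is of compact type because $f$ has a positive zero.

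*Case 3: $\tau<\infty$.* Rescale so that $\tau=\pi$. If $\zeta$ is a zero with $\operatorname{Im}\zeta=\pi$, then (12) shows that $2\zeta-2\pi i$ is a real zero. Hence $\zeta=\pi i$. By Proposition 3, parity and (12), the zero set is $\pi i\mathbb Z$. The order is $m$ at the even multiples of $\pi i$, and some $k\in\{1,\dots,m\}$ at the odd multiples. Thus $f=f_{m,k}$.

It remains to construct $X$. Each $Q_v$, for $v\in S_o$, is holomorphic on the half-strip $\Sigma\cap\{\operatorname{Re}t>0\}$. These functions are uniformly bounded at a fixed point $r\in(0,r_0)$. By (9) they are locally bounded on the half-strip, uniformly in $v$.

Joint analyticity in $(v,t)$ follows from Bernstein's classical argument. Let $\lambda$ map the half-strip conformally onto the unit disc with $\lambda(r)=0$, and write $Q_v=\sum_j a_j(v)\lambda^j$. The $a_j$ are holomorphic on a fixed complex neighbourhood of $S_o$, and there $|a_j|\le C^{j+1}$ for some constant $C$. On $S_o$ itself, $|a_j|\le C_\epsilon(1+\epsilon)^j$ for every $\epsilon>0$.

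Apply the two-constants theorem on complexified real lines in a chart. It gives $|a_j|\le C'_\epsilon(1+2\epsilon)^j$ on a complex neighbourhood of $S_o$ that does not depend on $j$. Hence $Q$ is analytic on $S_o\times(0,\infty)$.

Since $Q'>0$, formula (1) extends the metric near $o$ to an analytic Riemannian metric on $X=T_oM$. It is complete because $t$ is proper and 1-Lipschitz. It is harmonic with density $f$ by analyticity, so it has no conjugate points. Local isometries between complete simply connected analytic manifolds extend globally, so $X$ does not depend on $o$. ∎

## 7. Homogeneity at infinity, and finite volume

Let $X$ be as in Proposition 5. It is complete and Einstein with bounded curvature. By the standard derivative estimates, every $\nabla^jR$ is bounded.

A *Weyl invariant* is a complete contraction of a tensor product of the tensors $\nabla^jR$. Prüfer, Tricerri and Vanhecke [PTV] proved that a Riemannian manifold whose Weyl invariants are all constant is locally homogeneous. A complete simply connected locally homogeneous manifold is homogeneous. Combining this with Heber's theorem gives:

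**(H)** A complete simply connected harmonic manifold with density $f_{m,k}$ and constant Weyl invariants is a Damek–Ricci space with $\dim\mathfrak z=k$.

Here the scale and $\dim\mathfrak z$ are read off from the zeros of the density.

Fix $o\in X$. We may now take $r_0=\infty$ in Lemma 1. Put $z=e^{-t}$. Since $F$ is semialgebraic in $z$, the metric (1) is analytic and semialgebraic in $(v,z)\in S_o\times(0,1)$. Derivatives of analytic semialgebraic functions are semialgebraic. Therefore:

**(S)** Every Weyl invariant, and also the function $|R'_{\dot\gamma_v(t)}|^2$, is a bounded continuous semialgebraic function of $(v,z)\in S_o\times(0,1)$.

**Proposition 6.** *For almost every $v\in S_o$, every sequence $t_i\to\infty$ has a subsequence along which $(X,\gamma_v(t_i))$ converges, in the pointed smooth topology, to a Damek–Ricci space with density $f$.*

*Proof.* Let $\Phi$ be a Weyl invariant. Its graph over $S_o\times(0,1)$ is semialgebraic of dimension $m+1$. So the frontier of the graph has dimension at most $m$ [BCR, §2.8]. The cluster values of $\Phi$ at a point $(v,0)$ form a compact interval. By the dimension bound, this interval is a single point for all $v$ outside a semialgebraic set of dimension less than $m$.

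There are countably many Weyl invariants. So for almost every $v$, all of them have limits at $(v,0)$. Fix such a $v$.

By (1) and (6), a unit speed curve satisfies, in polar coordinates,
$$|\dot t|\le1,\qquad |\dot v|^2\le\operatorname{tr}Q'=-(f'/f)'(t).$$
The last quantity tends to $0$ as $t\to\infty$. So in the coordinates $(v,z)$, balls of any fixed radius about $\gamma_v(t_i)$ shrink to the point $(v,0)$.

The injectivity radius of $X$ is infinite, and all $\nabla^jR$ are bounded. Hence a subsequence of the metrics, written in normal coordinates at $\gamma_v(t_i)$, converges smoothly on compact sets to a complete metric on $\mathbb R^n$. The limit is harmonic with density $f$, and its Weyl invariants are constant. Now apply (H). ∎

Propositions 5 and 6 prove **Theorem A**.

*Proof of Theorem C.* If the volume is finite, almost every unit vector is recurrent by Poincaré's theorem. So it suffices to prove the second statement. By Theorem A, we may assume that the universal cover of $M$ is a manifold $X$ as above.

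Let $\phi^t$ be the geodesic flow on $SM$. Let $\Phi:SM\to\mathbb R$ be either a Weyl invariant or the function $v\mapsto|R_v'|^2$. By (S), the limit of $\Phi(\phi^tv)$ as $t\to\infty$ exists for every $v$.

If $\phi^{t_i}v\to v$ with $t_i\to\infty$, then
$$\Phi(\phi^sv)=\lim_i\Phi(\phi^{s+t_i}v)$$
does not depend on $s$. So the derivative of $\Phi$ along the flow vanishes on a set of positive measure. This derivative is analytic, so it vanishes identically.

It follows that all Weyl invariants are constant. By (H), $X$ is a Damek–Ricci space. It also follows that $|R'_{\dot\gamma}|$ is constant along every geodesic $\gamma$ of $X$.

For left-invariant fields $Y$ we have $\nabla_\xi Y=0$ and $\nabla_Y\xi=-[\xi,Y]$. The first formula gives $\nabla_\xi R=0$, so $R'_{\pm\xi}=0$. The second shows that $a=\langle\dot\gamma,\xi\rangle$ satisfies
$$\dot a\le-\tfrac12(1-a^2).$$
So either $a\equiv1$ or $a\to-1$. In both cases $|R'_{\dot\gamma}|\to0$, by left invariance. Therefore $R'_v=0$ for all $v$, and $M$ is locally symmetric of rank one. ∎

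## 8. Proof of Theorem D

Let $R$ be an algebraic curvature tensor on $T=\mathbb R^n$, with $R_{ijij}$ the sectional curvature. The squared norm of a tensor is the sum of the squares of all its components, and repeated indices are summed.

The operator $h_{ij}\mapsto R_{ipjq}h_{pq}$ on $T\otimes T$ restricts to symmetric operators $\Lambda_R$ on $\Lambda^2T$ and $\mathsf S_R$ on $S^2T$. The Bianchi identity gives $(\Lambda_Rh)_{ij}=\frac12R_{ijpq}h_{pq}$. Hence
$$\operatorname{tr}\Lambda_R^2=\tfrac14|R|^2,\qquad \operatorname{tr}\mathsf S_R^2=\tfrac34|R|^2 .$$
The two standard cubic invariants are $\hat R=8\operatorname{tr}\Lambda_R^3$ and $\mathring R=\operatorname{tr}\Lambda_R^3+\operatorname{tr}\mathsf S_R^3$.

On a harmonic manifold, $R_{ipqr}R_{jpqr}$ is a constant multiple of $\delta_{ij}$, and the functions
$$112\hat R-32\mathring R-27|\nabla R|^2,\qquad |\nabla R|^2-\hat R-4\mathring R\tag{13}$$
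are constant. All three constants are determined by $f$. These are the Ledger and Lichnerowicz identities; see [AS, §2.2], which corrects misprints in [Be]. Eliminating $|\nabla R|^2$ shows that $f$ determines
$$\mathcal C(R):=17\hat R-28\mathring R=108\operatorname{tr}\Lambda_R^3-28\operatorname{tr}\mathsf S_R^3 .$$

**Lemma 7.** *Let $R^0$ be the curvature tensor of $\mathbb CH^N$, with $N\ge2$, or of $\mathbb HH^2$. Let $\mathcal Z$ be the set of algebraic curvature tensors for which the Ricci tensor, the tensor $R_{ipqr}R_{jpqr}$, the quartic form $\operatorname{tr}R_v^2$ and the number $\mathcal C(R)$ are the same as for $R^0$. Then the orbit $O(n)R^0$ is open in $\mathcal Z$.*

*Proof.* Multiply all tensors by a negative constant, so that $R^0$ has sectional curvature in $[1,4]$. Let $J_1,\dots,J_k$ be the complex structures, so that $k=1$ or $k=3$. Then $R^0=R^{\rm sph}+\sum_aR^{J_a}$. Here $R^{\rm sph}$ has constant curvature $1$, and for a 2-form $\omega$,
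$$R^\omega_{ijpq}=\omega_{ip}\omega_{jq}-\omega_{iq}\omega_{jp}+2\omega_{ij}\omega_{pq}.$$

On $T\otimes T$, put $\mathcal J=\sum_aJ_a\otimes J_a$ and $\Pi=\sum_a\langle J_a,\cdot\rangle J_a$. The eigenvalues of $\mathcal J$ are $k$ and $-1$. Also $\Pi^2=n\Pi$ and $\mathcal J\Pi=(2-k)\Pi$. Write $\Lambda_0$ and $\mathsf S_0$ for the operators of $R^0$. On $\Lambda^2T$ and on trace-free symmetric tensors, respectively,
$$\Lambda_0=1+\mathcal J+\Pi,\qquad \mathsf S_0=3\mathcal J-1,$$
$$\Lambda_0^2=(k+1)(1+\mathcal J)+(n+6-2k)\Pi,\qquad \mathsf S_0^2=(9k-15)\mathcal J+9k+1 .$$

**Step 1: a limiting direction.** Suppose the lemma is false. Then there are tensors $R^0+\eta\in\mathcal Z$ with $\eta\ne0$, $\eta\to0$, and $\eta$ orthogonal to the orbit at $R^0$. Each $\eta$ is Ricci-flat, and $\langle R^0,\eta\rangle=-\frac12|\eta|^2$.

Pass to a subsequence such that $\eta/|\eta|\to\varepsilon$. Then $\varepsilon$ is Ricci-flat, $|\varepsilon|=1$, and
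$$\varepsilon\perp h\cdot R^0\ \text{ for all }h\in\mathfrak{gl}(T),\qquad \sum_a\varepsilon(v,J_av,v,J_av)=0\ \text{ for all }v.\tag{14}$$
Here $h$ acts as a derivation. For skew $h$, the first condition is orthogonality to the orbit. For symmetric $h$, it is the linearized condition on $R_{ipqr}R_{jpqr}$. The second condition is the linearized condition on $\operatorname{tr}R_v^2$.

**Step 2: the second variation of $\mathcal C$.** For Ricci-flat $\eta$, put $e=\operatorname{tr}(\Pi\Lambda_\eta)$. The operators $\Lambda_\eta$ and $\mathsf S_\eta$ are trace-free, and $\mathsf S_\eta$ kills the metric. Contracting with the Bianchi identity gives
$$\operatorname{tr}(\mathcal J\Lambda_\eta)=\tfrac12e,\qquad\operatorname{tr}(\mathcal J\mathsf S_\eta)=\tfrac32e,\qquad\langle R^0,\eta\rangle=6e .$$
Hence
$$108\operatorname{tr}(\Lambda_0^2\Lambda_\eta)-28\operatorname{tr}(\mathsf S_0^2\mathsf S_\eta)=(18n+222-90k)\langle R^0,\eta\rangle .$$
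Now expand $\mathcal C(R^0+\eta)=\mathcal C(R^0)$, divide by $3|\eta|^2$, and pass to the limit. This gives
$$\mu:=108\operatorname{tr}(\Lambda_0\Lambda_\varepsilon^2)-28\operatorname{tr}(\mathsf S_0\mathsf S_\varepsilon^2)=9n+111-45k.\tag{15}$$

We compute $\mu$ in a second way. Let $J_a^{(i)}$ denote $J_a$ acting on the $i$-th factor of $T^{\otimes4}$, and put $\mathcal J_{ij}=\sum_aJ_a^{(i)}J_a^{(j)}$. Then
$$\operatorname{tr}(\mathcal J\Lambda_\varepsilon^2)=\tfrac14\langle\mathcal J_{12}\varepsilon,\varepsilon\rangle,\qquad \operatorname{tr}(\mathcal J\Lambda_\varepsilon^2)+\operatorname{tr}(\mathcal J\mathsf S_\varepsilon^2)=\langle\mathcal J_{13}\varepsilon,\varepsilon\rangle .$$
Using the symmetries of $\varepsilon$, we obtain
$$\mu=\langle\mathcal M\varepsilon,\varepsilon\rangle+108\sum_a|\Lambda_\varepsilon J_a|^2,\tag{16}$$
where
$$\mathcal M=48+24(\mathcal J_{12}+\mathcal J_{34})-21\sum_a\bigl(J_a^{(1)}+J_a^{(2)}\bigr)\bigl(J_a^{(3)}+J_a^{(4)}\bigr).$$

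**Step 3: the complex case.** For every 2-form $\omega$ we have $\langle R^\omega,\varepsilon\rangle=6\langle\Lambda_\varepsilon\omega,\omega\rangle$. The 2-form $J_1$ is nondegenerate, so $\mathfrak{gl}(T)\cdot J_1=\Lambda^2T$. Each $h\cdot R^{\rm sph}$ is orthogonal to all Ricci-flat tensors. So (14) gives $\Lambda_\varepsilon J_1=0$.

The four operators $J_1^{(i)}$ commute and have eigenvalues $\pm\sqrt{-1}$. The eigenvalues of $\mathcal M$ are therefore $96$, $84$, $48$ and $-84$. By (16), $\mu\le96$. But (15) gives $\mu=18N+66\ge102$, a contradiction.

**Step 4: the quaternionic case.** Here (15) gives $\mu=48$. Label the irreducible representations of $Sp(2)\times Sp(1)$ by their dimensions, writing $35'$ for $S^4\mathbb C^4$. Then
$$\Lambda^2T=(10,1)+(1,3)+(5,3),\qquad S^2T=(1,1)+(5,1)+(10,3),$$
$$\Lambda^4T=(14+5+1,\,1)+(10+5,\,3)+(1,5).$$
Subtracting $\Lambda^4T$ and $S^2T$ from $S^2\Lambda^2T$, the Ricci-flat curvature tensors decompose as
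$$(35'+14+1,\,1)+(35+10+5,\,3)+(14+5+1,\,5).$$
This module has dimension $300$ and is multiplicity free. So the solutions of (14) form a sum of some of these summands. Four summands are excluded.

* $(1,1)$ is excluded by taking $h=I$ in (14).
* $(5,3)$ is the tangent space to the orbit.
* For $(10,3)$, choose a quaternionic basis in which $J_1=e^{12}+e^{34}+e^{56}+e^{78}$ and $\beta=e^{12}-e^{34}\in\mathfrak{sp}(2)$. Put $h=J_1\beta\in(10,3)\subset S^2T$. It commutes with $J_1$ and anticommutes with $J_2$ and $J_3$. So the sectional curvature $K(x,y)$ of $h\cdot(R^0-R^{\rm sph})$ is a nonzero multiple of $J_1(x,y)\beta(x,y)$. Then $K_{12}+K_{56}\ne K_{15}+K_{26}$, which shows that $h\cdot R^0$ has nonzero Weyl part.
* For $(14,1)$, take $h\in(5,1)\subset S^2T$. The equivariant map $R\mapsto\sum_aR(v,J_av,v,J_av)$ sends $h_{ip}h_{jq}-h_{iq}h_{jp}$ to $3h(v,v)^2$. These quartics are pullbacks of squares of linear functions under the Hopf map $S^7\to S^4$, so they span $(14,1)+(1,1)$. Since $(14,1)$ does not occur in $S^2T$, the map is injective on the Ricci-flat summand $(14,1)$.

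On each remaining summand $\mathcal M$ is a scalar. Indeed, $J_a^{(1)}+J_a^{(2)}$ kills $(10,1)$, and $\mathcal J$ equals $3$ on $(10,1)$ and $-1$ on $(5,3)$. Therefore:

* $(35',1)$ lies in $S^2(10,1)$, where $\mathcal M=192$.
* $(35,3)$ lies in the symmetrized product of $(10,1)$ and $(5,3)$, where $\mathcal M=96$.
* The summands $(\,\cdot\,,5)$ are totally symmetric in the $Sp(1)$ indices. On them every $\mathcal J_{ij}$ equals $-1$, so $\mathcal M=84$.

By (16), $\mu\ge84$. This contradicts $\mu=48$. ∎

*Proof of Theorem D.* (a) The space $\mathbb CH^1$ has constant curvature, so assume $N\ge2$. By Proposition 5 we may replace $M$ by $X$. A Damek–Ricci space with $k=1$ is complex hyperbolic, and one with $(n,k)=(8,3)$ is $\mathbb HH^2$ [BTV]. By Proposition 6, the curvature tensors of $X$ at suitable points converge, in suitable orthonormal frames, to the model tensor $R^0$.

All curvature tensors of $X$ lie in $\mathcal Z$. By Lemma 7, the compact orbit $O(n)R^0$ is open and closed in $\mathcal Z$. Since $X$ is connected, its curvature tensor lies in this orbit at every point. By (13), $|\nabla R|$ then has the same value as in the model, namely $0$. So $X$ is symmetric with curvature tensor $R^0$, and it is isometric to the model.

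(b) A nonsymmetric Damek–Ricci space is a counterexample in its dimension. Conversely, suppose there is none in dimension $n$, and let $M$ be as in case 3 of Theorem A. Then $f$ is the density of a noncompact rank one symmetric space.

Nonsymmetric Damek–Ricci spaces exist in every dimension $4N\ge12$ [BTV]. This rules out $\mathbb OH^2$ and $\mathbb HH^N$ for $N\ge3$. So $f$ is the density of $\mathbb RH^n$, $\mathbb CH^N$ or $\mathbb HH^2$. By Section 2 and part (a), $M$ is locally symmetric.

It remains to check the listed dimensions. Suppose $p=\dim\mathfrak v>0$. By the Radon–Hurwitz bound, $k$ is smaller than the largest power of $2$ dividing $p$. This excludes $p+k=2^j$, and it forces $k=1$ when $p+k=2^j+1$. For $p+k=7$ it leaves only $(p,k)=(6,1)$ and $(4,3)$. So all Damek–Ricci spaces of dimension $2^j+1$, $2^j+2$ or $8$ are symmetric. ∎
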